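\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}
\newcommand{\cS}{\mathscr S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\SL}{{\rm SL}_n}
\newcommand{\GL}{{\rm GL}_n}
\newcommand{\PGL}{{\rm PGL}_n}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Trop}{X^{\rm trop}(\Z)}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
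\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Positive bases of the classical ${\rm SL}_n$-skein algebras of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a closed surface of genus at least two, and let $\cS(\Sigma)$ be its classical $\SL$-skein algebra, which is the ring of functions on the $\SL$-character variety. For every $n\ge3$ we construct a basis of $\cS(\Sigma)$ that is preserved by the mapping class group and has non-negative integer structure constants. For $n=2$ such a basis was found by D.~Thurston.

The basis is indexed by the integral tropical points of a component $X$ of the $\PGL$-character variety, and its structure constants count holomorphic discs in $X$ with two poles. This gives a form of Fock--Goncharov duality for closed surfaces. The proof uses no cluster structure on $\cS(\Sigma)$. The coefficients of a web in the basis are virtual counts of equivariant maps from its dual complex to an affine building.
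\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper $n\ge3$, and $\Sigma$ is a closed connected oriented surface of genus $g\ge2$. We put $\pi=\pi_1(\Sigma)$ and $d=(2g-2)(n^2-1)$. Algebras and varieties are over $\C$.

\subsection{Background}

\subsubsection{Positive bases of skein algebras}
The $\SL$-skein algebra of a surface is spanned by $n$-webs, and its product is superposition \cite{Sik05,LS}. When the quantum parameter equals $1$, it becomes the coordinate ring of the character variety \cite{Sik01,Sik05}. A basis is called \emph{positive} if its structure constants are non-negative. D.~Thurston proved that the bracelets form a positive basis of the classical ${\rm SL}_2$-skein algebra \cite{Thu14}.

In higher rank, positive bases have come from cluster algebras. Fock and Goncharov predicted that functions on a moduli space of $G$-local systems have a positive basis indexed by the tropical points of a Langlands dual moduli space \cite{FG06}. For a large class of surfaces with punctures, this follows from work of Gross--Hacking--Keel--Kontsevich \cite{GHKK} and Goncharov--Shen \cite{GS18}. For polygons, Cao, Huang and Wang identified the reduced stated $\SL$-skein algebra with a quantum cluster algebra \cite{CHW}. Huang and Wang then obtained a positive basis from a monoidal categorification \cite{HW}; their paper is the starting point of this one.

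All these higher rank results begin with an ideal triangulation, which a closed surface does not have. For closed surfaces and $n=3$ there are coordinates on the web basis \cite{SW}. To our knowledge, however, no positive basis was known for any $g\ge2$ and $n\ge3$, even classically.

\subsubsection{Affine Grassmannians and mirror symmetry}
We draw on two circles of ideas. The first is the geometric Satake correspondence \cite{MV}. Fontaine, Kamnitzer and Kuperberg evaluated webs in a disc using configurations in an affine building \cite{FKK}. Goncharov and Shen indexed the resulting bases by tropical points and proposed an extension to decorated surfaces \cite{GS15}; see also Le's higher laminations \cite{Le}. Multiplication by fusion of cycles goes back to Anderson \cite{And} and was established for Mirkovi\'c--Vilonen cycles in \cite{BKK}.

The second is mirror symmetry for log Calabi--Yau varieties \cite{GHK}. There a volume form singles out a set of valuations \cite{KS,MN}, and one multiplies these valuations by counting curves or discs \cite{GrS,KY,KW}. Log Calabi--Yau compactifications of character varieties have recently been studied in \cite{AB,Kim,Su}.

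\subsection{A positive basis for closed surfaces}

Let $\cS(\Sigma)$ be the classical $\SL$-skein algebra (\S\ref{sub-networks}). Let $X$ be the component of the $\PGL$-character variety of $\Sigma$ on which the product of commutators equals $\zeta=e^{2\pi i/n}$. It has dimension $d$ and carries the Liouville form $\Omega$ of Goldman's symplectic structure. The set $\Trop$ of \emph{integral tropical points} consists of the families of formal loops in $X$ whose volume with respect to $\Omega$ is maximal (Definition~\ref{def-trop}). It is a quotient of $\Z^d$ by an action of the symmetric group $S_n$ (Proposition~\ref{prop-FN}). The family of loops without a pole is denoted by $0$.

\begin{maintheorem}\label{thmA}
The algebra $\cS(\Sigma)$ has a basis $\{\vartheta_u\mid u\in\Trop\}$ with the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\vartheta_0=1$, and $f(\vartheta_u)=\vartheta_{f(u)}$ for every mapping class $f$ of $\Sigma$.
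\item $\vartheta_v\vartheta_w=\sum_u c_{vw}^u\vartheta_u$ with $c_{vw}^u\in\Z_{\ge0}$.
\end{enumerate}
\end{maintheorem}

The structure constants are non-negative because they are cardinalities.

\begin{maintheorem}[Lemma~\ref{lem-two} and \S\ref{sub-proof}]\label{thmB}
Let $\rho$ be a general meromorphic disc in $X$ with a single pole, of type $u$, at the origin. Then $c_{vw}^u$ is the number of discs near $\rho$ that have a pole of type $v$ at $0$, a pole of type $w$ at a small $\epsilon\neq0$, and satisfy a general transverse boundary condition. Each disc is counted once.
\end{maintheorem}

\begin{maincorollary}\label{corC}
The ring $\C[\Hom(\pi,\SL)]^{\SL}$ has a basis indexed by $\Trop$ with structure constants in $\Z_{\ge0}$. The basis is canonical for odd $n$ and depends only on a spin structure for even $n$.
\end{maincorollary}

Compared with a polygon, a closed surface presents three difficulties.
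\begin{enumerate}
\item There is no cluster chart from which to read off the index set.
\item The relation in $\pi$ imposes infinitely many equations on configurations in the building. Their solution space has excess dimension, so the natural cycles are not effective.
\item Webs have no known normal form, so there is no evident candidate for a basis.
\end{enumerate}
The proof deals with these in four steps.

The first step describes $\Trop$. Cutting $\Sigma$ along a separating curve $\gamma$ shows that an $S_n$-cover of $X$ is birational to a torus on which $\Omega$ is the invariant form.

The second step attaches a linear functional $\ev_u$ on $\cS(\Sigma)$ to each $u\in\Trop$. Its value on a web is the virtual number of ways to assign lattices to the faces of the web, equivariantly for a general local system of type $u$. This number may be negative.

The third step places two webs at different points $0$ and $\epsilon$ of the disc. Conservation of number then gives
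\[
\ev_u(ab)=\sum_{\rho'}\ev_{v(\rho')}(a)\,\ev_{w(\rho')}(b),
\]
where $\rho'$ runs over a finite set of discs (Theorem~\ref{thm-product}). All excess contributions are absorbed by the two factors, and the discs themselves carry no signs.

The last step shows that the $\ev_u$ are dual to a basis. We construct elements that are unitriangular with respect to the valuations of the eigenvalues of $\rho(\gamma)$. Here it matters that $\gamma$ separates. A growth estimate then shows that these elements span, which replaces a normal form for webs.

Our results concern the classical algebra. We do not prove positivity at a generic quantum parameter, and we do not construct a categorification. The counts in Theorem~\ref{thmB} are modelled on those of \cite{KY,KW}, but we neither use those papers nor prove that the two definitions agree.

\subsection{Organization of the paper}
Section~\ref{sec-pre} collects the facts we quote. Sections~\ref{sec-trop} and~\ref{sec-discs} treat tropical points and meromorphic discs. Section~\ref{sec-ev} constructs the functionals and proves the product formula. Section~\ref{sec-basis} completes the proofs of the main results.

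\section{Preliminaries}\label{sec-pre}

Put $O=\C[[z]]$, $K=\C((z))$, $H=\PGL$ and $\fh=\operatorname{Lie}H$. Coweights of $H$ are identified with weights of $\SL$.

\subsection{Networks}\label{sub-networks}
A \emph{label} is one of the weights $\varpi_0=0,\varpi_1,\dots,\varpi_{n-1}$, and $V_{\varpi_k}=\Lambda^k\C^n$. We write $\lambda^*$ for the dual weight and
\[
\Inv(\lambda_1,\dots,\lambda_k)=(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_k})^{\SL}.
\]
We give $\operatorname{Rep}\SL$ the pivotal structure in which $\C^n$ has dimension $(-1)^{n-1}n$.

A \emph{network} is a finite graph $\Gamma$ embedded in $\Sigma$, with a label $\lambda_e$ on each oriented edge and an invariant tensor $b_x$ at each vertex $x$. Reversing an edge dualizes its label. The space $\cS=\cS(\Sigma)$ is spanned by networks, modulo isotopy and the linear relations that hold in a disc. To multiply two networks, one superposes them and places the flip $V_\lambda\otimes V_\mu\to V_\mu\otimes V_\lambda$ at each crossing. This is the $\SL$-skein algebra over $\C$ with quantum parameter $1$ \cite{Sik05,CKM,LS}.

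\begin{theorem}[{\cite{Sik01,Sik05}, \cite[\S11]{Sim}}]\label{thm-domain}
A spin structure, which is needed only for even $n$, gives an isomorphism $\cS\cong\C[\Hom(\pi,\SL)]^{\SL}$. It sends a network, up to sign, to the function obtained by contracting its tensors with holonomies. This ring is a domain of Krull dimension $d$.
\end{theorem}

A network is \emph{cellular} if its faces are discs. Any network can be made cellular by adding edges labelled $0$. The relations between cellular networks are generated by isotopy, linearity in each $b_x$, and three moves:
\begin{enumerate}[label=(M\arabic*)]
\item contract an edge joining two different vertices, and compose their tensors;
\item remove a loop that bounds a face, and contract the two corresponding tensor factors;
\item delete an edge labelled $0$ that separates two different faces.
\end{enumerate}
Indeed, (M1) and (M2) collapse a connected piece inside a disc to one vertex. Two ways of adding edges labelled $0$ are related to their common refinement by (M1) and (M3).

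\subsection{Polygons of lattices}
Let $\Gr=H(K)/H(O)$, with base point $L_0$. We call its points \emph{lattices}. Two lattices have a distance $\dist(L,L')$, which is a dominant coweight. Put
\[
\Gr^\lambda=\{L\mid \dist(L_0,L)=\lambda\},\qquad \delta(\lambda)=\dim\Gr^\lambda .
\]
The group $H(O)$ acts transitively on $\Gr^\lambda$, with connected stabilizers. If $\lambda=\lambda_1+\dots+\lambda_r$ is a sum of labels, then two lattices at distance $\lambda$ are joined by a unique chain with steps $\lambda_1,\dots,\lambda_r$.

For dominant coweights $\lambda_i$, the \emph{polygon variety} is
\[
Q(\lambda_1,\dots,\lambda_k)=\{(L_1,\dots,L_k)\mid L_k=L_0,\ \dist(L_{i-1},L_i)=\lambda_i\}.
\]
It is projective when the $\lambda_i$ are labels. Semismallness of convolution \cite{MV} gives
\begin{equation}\label{eq-semismall}
\dim Q(\lambda_1,\dots,\lambda_k)\le\tfrac12\textstyle\sum_i\delta(\lambda_i).
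\end{equation}
A \emph{top cycle} is a linear combination of components attaining this bound. Top cycles are $H(O)$-invariant, so they are cycles of polygons up to isomorphism.

\begin{theorem}[{\cite{MV}, \cite[\S4]{FKK}, \cite{FK}}]\label{thm-satake}
For labels $\lambda_i$, the space $\Inv(\lambda_1,\dots,\lambda_k)$ is identified with the space of top cycles on $Q(\lambda_1,\dots,\lambda_k)$, compatibly with rotation. Under this identification:
\begin{enumerate}[label={\rm(\alph*)}]
\item The composition in {\rm(M1)} glues two polygons along a side.
\item The contraction in {\rm(M2)} is the refined intersection with the locus $L_{i-1}=L_{i+1}$, followed by the push-forward that forgets $L_i$.
\item Consider quadrilaterals of bundles on the $z$-line in which two opposite sides are modifications of type $\lambda$ at $0$, and the other two are modifications of type $\mu$ at $\epsilon$. For $\epsilon\ne0$ they form $\Gr^\lambda\times\Gr^\mu$. The specialization of this cycle at $\epsilon=0$ is the flip.
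\end{enumerate}
\end{theorem}

Part (c) is the definition of the commutativity constraint by fusion. The signs agree with those of \S\ref{sub-networks}. By (b), a circle labelled $\varpi_1$ is the Euler number $(-1)^{n-1}n$ of $T^*\mathbb P^{n-1}$, and the cycle in (c) has coefficient $+1$ on the Cartan component.

\subsection{The dual character variety}\label{sub-X}
For $t=(A_1,B_1,\dots,A_h,B_h)\in H^{2h}$, the product $\Pi(t)=\prod_i[A_i,B_i]$ is a well-defined element of $\SL$. Put
\[
\mathbf X=\{t\in\GL^{2g}\mid\Pi(t)=\zeta\}/H,\qquad X=\{t\in H^{2g}\mid\Pi(t)=\zeta\}/H .
\]
Every tuple occurring in $\mathbf X$ generates the algebra $\operatorname{Mat}_n$. Hence $H$ acts freely on these tuples, and $\mathbf X$ is a smooth affine variety. The map $\det\colon\mathbf X\to(\C^\times)^{2g}$ is smooth, and its fibres are connected of dimension $d$ \cite{HT,HRV}. The variety $X$ is the quotient of any fibre by the finite group $\Hom(\pi,\mu_n)$.

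Let $\Omega$ be the Liouville form of Goldman's symplectic structure, on $X$ and on these fibres. Up to a constant, it is the volume form obtained from the invariant forms on $H^{2g}$, $\SL$ and $H$ by taking the fibre of $\Pi$ and then the quotient \cite[\S4]{Wit}.

\subsection{Dimensions of sets of loops}
Let $V$ be a smooth $K$-variety with a volume form, and let $x\in V(K)$. A $\C$-subspace $T\subset T_xV$ that is commensurable with $O$-lattices has an integer \emph{dimension}. By definition, this is its relative dimension with respect to a lattice on which the form is a unit.

We consider bounded subsets of $V(K)$ defined by conditions on finitely many Laurent coefficients. Such sets have irreducible components, and the dimension of a component is that of its tangent space at a general point. \emph{General} always means outside a countable union of proper closed conditions on coefficients. For invariant forms, $H(O)$ has dimension $0$ and $H(O)z^\lambda H(O)$ has dimension $\delta(\lambda)$. The stabilizer of two lattices at distance $\lambda$ has dimension $-\delta(\lambda)$. Inside $H(K)^r$, these notions reduce to the usual ones after dividing by a deep congruence subgroup.

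\begin{lemma}\label{lem-P}
The set $P_h(\nu)=\{t\in H(K)^{2h}\mid\dist(L_0,\Pi(t)L_0)=\nu\}$ has dimension at most $\delta(\nu)/2$.
\end{lemma}

\begin{proof}
Apply the initial subwords of $\Pi(t)$ to $L_0$. This gives a polygon with $2h$ pairs of sides, of lengths $\lambda_e$ and $\lambda_e^*$, and one more side of length $\nu^*$. Fix the $\lambda_e$. By \eqref{eq-semismall}, these polygons have dimension at most $\sum_e\delta(\lambda_e)+\delta(\nu)/2$.

The side pairings form another basis of the free group, and a change of basis preserves the invariant form up to sign. For a given polygon, the pairing of the sides $e$ ranges over a coset of a connected group of dimension $-\delta(\lambda_e)$. Adding these dimensions gives the bound.
\end{proof}

\section{Tropical points of the dual character variety}\label{sec-trop}

\subsection{Cells}
For $\kappa\in\Z^{2g}$, let $X_\kappa\to\C^\times$ be the pull-back of $\det$ along $z\mapsto z^\kappa$. Every $\rho\in H(K)^{2g}$ with $\Pi(\rho)=\zeta$ lifts to a point of $X_\kappa(K)$, where $\kappa$ is unique modulo $n$.

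A \emph{model} is a smooth scheme $\cY\to\C$ that equals some $X_\kappa$ over $\C^\times$ and has an irreducible fibre $\cY_0$ over $0$. We call $Z=\cY(O)\subset X_\kappa(K)$ a \emph{cell}. Its tangent spaces are $O$-lattices, and
\[
\dim Z=-\operatorname{ord}_{\cY_0}\Omega .
\]
Fix an affine embedding of $\mathbf X$. By N\'eron smoothening \cite[\S\S3.1, 3.6]{BLR}, the points of $X_\kappa(K)$ whose coordinates have poles of order at most $N$ form a finite union of cells.

The divisor $\cY_0$ defines a valuation on the function field of $X\times\C$ in which $z$ has value $1$. It is computed by evaluating functions at a general point of $Z$.

\begin{definition}\label{def-trop}
The set $\Trop$ consists of the valuations defined by cells of dimension $0$. The valuation of such a cell is called its \emph{type}.
\end{definition}

Two cells of the same type have models that agree on an open set meeting the special fibre, up to rescaling the matrices. Their general points therefore give the same $H(K)$-local systems. The mapping class group acts on $\Trop$, since it preserves $X$ and $\Omega$.

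\subsection{Coordinates along a separating curve}\label{sub-FN}
Choose a curve $\gamma$ that cuts $\Sigma$ into surfaces $\Sigma_1$ and $\Sigma_2$ of genera $g_1,g_2\ge1$. Write $\rho=(\rho_1,\rho_2)$, so that $\Pi(\rho_1)\Pi(\rho_2)=\zeta$. Let $T\subset\SL$ and $T_H\subset H$ be the diagonal tori.

Let $X_i$ be the variety of $H$-local systems on $\Sigma_i$ with regular semisimple boundary monodromy and an ordering of its eigenlines. The group $S_n$ acts by changing the ordering. Fock--Goncharov coordinates identify $X_i$ birationally with a torus $\bT_i$ \cite{FG06}. In these coordinates the ratios of the boundary eigenvalues are monomials, and Goldman's bracket is log-canonical \cite{FG06,Sun}. The local system is a rational function $\rho_i(y_i)$ of $y_i\in\bT_i$, and we choose this function so that $\Pi(\rho_i(y_i))$ is diagonal.

The maps $\bT_i\to T$ given by $\Pi(\rho_1)$ and $\zeta\Pi(\rho_2)^{-1}$ are monomial up to constants. Their general fibres are connected \cite{HLRV}. After choosing an origin,
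\[
\bT=(\bT_1\times_T\bT_2)\times T_H
\]
is therefore a torus of dimension $d$. For $y=(y_1,y_2,\tau)\in\bT$, put
\[
\rho(y)=\bigl(\rho_1(y_1),\ \tau\rho_2(y_2)\tau^{-1}\bigr).
\]
The map $y\mapsto\rho(y)$ is birational to the $S_n$-cover of $X$ that orders the eigenlines of $\Pi(\rho_1)$.

The pull-back of $\Omega$ is a non-zero invariant form on $\bT$. Indeed, by \cite{Gol}, translation of $\tau$ is Hamiltonian, with moment map the logarithm of the eigenvalues. The reduced spaces are the products of the fibres of $\bT_i\to T$, whose symplectic forms are log-canonical.

A cocharacter $\mathbf u$ of $\bT$ defines a monomial valuation on $\bT\times\C$. It is computed at general points of $z^{\mathbf u}\bT(O)$.

\begin{proposition}\label{prop-FN}
Every cell has dimension at most $0$. The elements of $\Trop$ are exactly the restrictions of the monomial valuations $\mathbf u$. Each comes from one $S_n$-orbit of such valuations.
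\end{proposition}

\begin{proof}
Extend the valuation of a cell $Z$ to $\bT\times\C$, and let $a_j\in\mathbb Q$ be the values of the coordinates $y_j$. After adjoining a root of $z$, the functions $z^{-a_j}y_j$ are units at the generic point of the special fibre, and $\Omega$ is the wedge product of their logarithmic differentials. Thus $\dim Z\le0$. Equality holds exactly when the residues of these units are algebraically independent.

Suppose equality holds. A non-trivial element of the inertia group would send an eigenvalue $\mu_i$ of $\Pi(\rho_1)$ to another eigenvalue $\mu_j$. The residue of $\mu_i/\mu_j$ would then be a root of unity. This contradicts algebraic independence, because $\mu_i/\mu_j$ is a non-constant monomial. So the extension is unramified, the $a_j$ are integers, and the extended valuation is monomial. All extensions form one $S_n$-orbit.

Conversely, the general points of $z^{\mathbf u}\bT(O)$ have bounded poles, so they lift to a single cell. Its tangent spaces contain those of $z^{\mathbf u}\bT(O)$, which have dimension $0$. Hence the cell has dimension $0$, and its valuation is the restriction of $\mathbf u$.
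\end{proof}

For $u\in\Trop$, let $\nu(u)$ be the dominant coweight formed by the valuations of the eigenvalues of $\Pi(\rho_1)$. A \emph{dominant lift} of $u$ is a cocharacter $\mathbf u=(\mathbf u_1,\mathbf u_2,\mathbf u_\tau)$ that restricts to $u$ and maps to $\nu(u)$ under $\bT\to T$. One exists by reordering the eigenlines.

\subsection{A distinguished lattice}
Fix a dominant lift $\mathbf u$, put $\nu=\nu(u)$, and let $W_\nu\subset S_n$ be the stabilizer of $\nu$.

\begin{lemma}\label{lem-weyl}
The birational action of $W_\nu$ on $\bT_1$ fixes the monomial valuation $\mathbf u_1$.
\end{lemma}

\begin{proof}
It suffices to treat a simple reflection $s_i\in W_\nu$. It preserves the invariant form up to sign, so it sends monomial valuations to monomial valuations, as in the last proof. We show that it does not change the values of the coordinates, using the description of the Weyl group action in \cite{GS18}.

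Regard the boundary of $\Sigma_1$ as a puncture. Pass to a finite cover in which no ideal triangle has two corners at the same puncture. There $s_i$ is the product of the reflections at the individual punctures $p$, which we apply one at a time.

On the universal cover, the coordinates are ratios of determinants built from bases $e_1,\dots,e_n$ adapted to the flags. The reflection at $p$ replaces $e_i$ by $e_i+ce_{i+1}$. It changes only the determinants $x_j$, $j\in\Z$, in the row at level $i$ around $p$, and it multiplies $x_j$ by a factor $1+c\xi_j$. By the Pl\"ucker relation, the differences $R_j=\xi_{j+1}-\xi_j$ are monomials, and each $R_{j+1}/R_j$ is a Fock--Goncharov coordinate or its inverse.

If the row has period $r$, the monodromy acts by $\xi_{j+r}=\alpha\xi_j+\beta$, where $\alpha^{\pm1}$ is the ratio of the $i$-th and $(i+1)$-st eigenvalues. The fixed point of this affine map is $-1/c$. Therefore
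\[
1+c\xi_j=\frac{c}{\alpha-1}\,(R_j+R_{j+1}+\dots+R_{j+r-1}),\qquad R_{j+r}=\alpha R_j .
\]
The common factor cancels in the coordinates, so the transformation is subtraction-free. Since $\alpha$ has valuation $0$, the minimum of the valuations of $R_j,\dots,R_{j+r-1}$ is independent of $j$. It therefore cancels as well.
\end{proof}

For $w\in S_n$ there is a unique rational map $k_w$ from $\bT_1$ to the normalizer of $T_H$ with
\[
\rho_1(wy_1)=k_w(y_1)\rho_1(y_1)k_w(y_1)^{-1}.
\]

\begin{lemma}\label{lem-fixed}
There is a coweight $x=x(\mathbf u)$ of $H$ such that $z^{-x}k_w(y_1)z^x\in H(O)$ for all $w\in W_\nu$ and general $y_1\in z^{\mathbf u_1}\bT_1(O)$. One can take $|x|\le C(1+|\mathbf u|)$, with $C$ independent of $\mathbf u$.
\end{lemma}

\begin{proof}
The $k_w$ form a cocycle. By Lemma~\ref{lem-weyl}, their valuations define an affine action of $W_\nu$ on the coweight lattice $\Z^n/\Z$, and we need a fixed point. The obstruction lies in
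\[
H^1(W_\nu,\Z^n/\Z)=\ker\bigl(H^2(W_\nu,\Z)\to H^2(W_\nu,\Z^n)\bigr).
\]
By Shapiro's lemma, this is the group of characters of $W_\nu$ that are trivial on the stabilizer of each of $1,\dots,n$. It vanishes, because $W_\nu$ is generated by transpositions and a transposition has a fixed point when $n\ge3$.

The valuations of the rational functions $k_w$ are $O(1+|\mathbf u|)$. The barycentre of the orbit of $0$ is thus a rational fixed point of this size. An integral fixed point lies within a bounded distance of it.
\end{proof}

This is the only place where we use $n\ge3$.

\section{Meromorphic discs}\label{sec-discs}

Let $\bD$ be a closed disc centred at $0$. Let $\cW$ be the Banach algebra of absolutely convergent Fourier series on $\partial\bD$, and let $\cW_+\subset\cW$ consist of those that extend holomorphically to $\bD$. The sections of $X_\kappa$ over $\partial\bD$ of class $\cW$ form a Banach manifold $\cL$.

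For a cell $Z=\cY(O)$, the sections of $\cY$ over $\bD$ of class $\cW_+$ form a Banach manifold $Z(\bD)$ immersed in $\cL$. Its tangent spaces are $\cW_+$-lattices. The value of $\Omega$ on a basis of such a lattice has winding number $-\dim Z$.

Suppose that $\dim Z=0$ and $\rho\in Z(\bD)$. A \emph{boundary condition} at $\rho$ is a holomorphic map $h$ from a neighbourhood of $\rho$ in $\cL$ to a Banach space, whose restriction to $Z(\bD)$ is a local isomorphism. It exists because a $\cW_+$-lattice has a closed complement. We call $S=h^{-1}(h(\rho))$ a \emph{slice}.

Let $\cN_N\subset\cL$ be the set of loops whose coordinates lie in $z^{-N}\cW_+$. It is a finite union of manifolds $Z'(\bD)$. Near $\rho$, the Toeplitz index theorem gives
\begin{equation}\label{eq-index}
h|_{Z'(\bD)}\ \text{ is Fredholm of index }\dim Z'\le0 .
\end{equation}
Take $N$ so large that $Z(\bD)\subset\cN_N$. We call $\rho$ \emph{$N$-good} if $\cN_N$ and $Z(\bD)$ have the same germ at $\rho$, and \emph{good} if this holds for all large $N$.

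\begin{lemma}\label{lem-good}
The points of $Z(\bD)$ that are not $N$-good form, locally, a proper analytic subset. In particular, the good points are residual.
\end{lemma}

\begin{proof}
Choose polynomial equations that cut out $X_\kappa$ transversally along the circle $\rho(\partial\bD)$. General linear combinations of generators of its ideal will do. Near $\rho$, these equations define $\cN_N$ inside a finite sum of copies of $z^{-N}\cW_+$.

After clearing poles, their derivative is a matrix over $\cW_+$ that is surjective on $\partial\bD$. It therefore has a complemented kernel and a finite-dimensional cokernel. So $\cN_N$ is locally defined by finitely many equations in a Banach manifold.

Such a set has locally finitely many irreducible components, with the usual dimension theory \cite{Ram}. By Baire's theorem, each component has an open subset contained in some $Z'(\bD)$. By \eqref{eq-index}, no component has smaller codimension than $Z(\bD)$. Hence $Z(\bD)$ is a component, and the other components meet it in proper analytic subsets.
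\end{proof}

Now allow a second pole. Let $\cN_N^{(2)}$ be the space of pairs $(\epsilon,\rho')$, where $\rho'$ is a meromorphic map from $\bD$ to $\mathbf X$ with poles of order at most $N$ at $0$ and $\epsilon$, and with determinant $z^{\kappa'}(z-\epsilon)^{\kappa''}$. Here $\kappa'$ and $\kappa''$ range over representatives modulo $n$ with $\kappa'+\kappa''\equiv\kappa$, and the pole orders add when $\epsilon=0$. Rescaling the matrices identifies the boundary value of $\rho'$ with a point of $\cL$.

\begin{lemma}\label{lem-two}
Let $\rho\in Z(\bD)$ be good and let $h$ be a boundary condition. There is a neighbourhood of $(0,\rho)$ in $\cN_N^{(2)}$ on which $(\epsilon,h)$ is proper over a small ball. For $(\epsilon,\eta)$ in a residual subset of this ball, the fibre $\mathcal D$ is finite. Moreover, each $\rho'\in\mathcal D$ has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
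\item Its germs at $0$ and $\epsilon$ lie in cells $Z'$ and $Z''$ of dimension $0$, and its restrictions to small discs around these points are good.
\item The map $h$ is a local isomorphism at $\rho'$ on the manifold of discs with germs in $Z'$ and $Z''$.
\end{enumerate}
\end{lemma}

We write $v(\rho')$ and $w(\rho')$ for the types of $Z'$ and $Z''$.

\begin{proof}
As in Lemma~\ref{lem-good}, the space $\cN_N^{(2)}$ is locally a closed subset of a Banach manifold on which $(\epsilon,h)$ is Fredholm. Since $\rho$ is good, it is an isolated point of its fibre. Fredholm maps are locally proper, which gives the first assertion.

Over $\epsilon\ne0$, the space is a finite union of manifolds indexed by pairs of cells $(Z',Z'')$. Each consists of the sections of the smooth family obtained by gluing the two models. On it, $(\epsilon,h)$ has index $\dim Z'+\dim Z''$, by the winding number computation in \eqref{eq-index}. By Proposition~\ref{prop-FN}, this is negative unless both cells have dimension $0$. The Sard--Smale theorem \cite{Sma} now gives finiteness, (b), and the first part of (a).

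Restriction to a small disc around one pole has a derivative with dense image, by Runge's theorem. Lemma~\ref{lem-good} then shows that the points whose restrictions are not good form a meagre set. Where $(\epsilon,h)$ is a local isomorphism, the image of this set is meagre too, and we avoid it.
\end{proof}

\section{Evaluation of webs at tropical points}\label{sec-ev}

\subsection{Decorations by lattices}
Let $\mathbf{Gr}=H(\cW)/H(\cW_+)$. This is the Banach manifold of $H$-bundles on $\bD$ trivialized on the boundary \cite{PS}, and we again call its points lattices. The modifications of a given lattice at a given interior point form a copy of $\Gr$.

Let $\Gamma$ be a cellular network and $\rho\in\cL$. A \emph{decoration} of $\rho$ assigns a lattice to each face of the lift of $\Gamma$ to the universal cover, $\rho$-equivariantly. The lattices on the two sides of an edge $e$ must differ by a modification of type $\lambda_e$ at $0$. Let $Y(\Gamma)$ be the space of decorated loops. We also use the variant in which some edges are modifications at a second point $\epsilon$.

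\begin{lemma}\label{lem-proper}
The map $Y(\Gamma)\to\cL$ is proper, and its image lies in some $\cN_N$. The same holds in the family over $\epsilon$, with $\cN_N^{(2)}$ in place of $\cN_N$. Away from the poles, all lattices of a decoration coincide and are determined by $\rho$.
\end{lemma}

\begin{proof}
Let $L$ be the lattice of a face, and put $q=z(z-\epsilon)$. For $\beta\in\pi$, the lattice $\rho(\beta)L$ is a modification of $L$ of bounded type, supported at the poles. This proves the statement about the image. It also gives $q^N\rho(\beta)\in\End(L)$ for $N$ depending on $\beta$ and $\Gamma$.

Choose $n^2$ linear combinations of these matrices that form a basis of $\operatorname{Mat}_n$ along $\partial\bD$. They span a $\cW_+$-lattice $A$ that varies holomorphically with $\rho$. We have
\[
A\subset\End(L)\subset A^\vee,
\]
where $A^\vee$ is the dual for the trace form. The space $A^\vee/A$ has finite and locally constant dimension. So $\End(L)$, and hence $L$, varies in a closed subset of a Grassmannian bundle. This proves properness.

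At a point where $\rho$ is regular, its matrices generate the full matrix algebra. This determines the lattice there, also in families.
\end{proof}

We present $Y(\Gamma)$ as a zero locus. Let $Y^\circ(\Gamma)$ be the space of the following data, modulo $H(\cW)$ acting at each vertex:
\begin{itemize}
\item at each vertex $x$, a polygon in $\mathbf{Gr}$ whose sides have the labels around $x$;
\item for each edge, an element of $H(\cW)$ carrying the side at one end to the side at the other.
\end{itemize}
We work near $Y(\Gamma)$ and lift the gluing elements to $\GL$ with fixed determinants. The action is then free and has slices.

Going around a face $f$ gives an automorphism $m_f$ of its lattice. The space $Y(\Gamma)$ is the zero locus of the holomorphic section $(\log m_f)_f$ of a Banach bundle on $Y^\circ(\Gamma)$.

Let $Q_x$ be the polygon variety at $x$. For large $k$, put
\[
\cQ=\prod_x\,[Q_x/H(O/z^k)].
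\]
The map $Y^\circ(\Gamma)\to\cQ$ is smooth, with Banach manifolds as fibres, because $H(\cW)$ acts transitively on the sides of a given type. By Theorem~\ref{thm-satake}, the tensors $b_x$ define a cycle $b$ on $\cQ$.

\subsection{Virtual counts}
We use the following standard construction. Suppose that a space is smooth over a quotient stack $\cQ$ of finite type, with Banach manifolds as fibres. Let $s$ be a holomorphic section of a Banach bundle on it. Assume that the fibrewise derivative of $s$ is Fredholm and that the zero space $Y_s$ is projective.

By the implicit function theorem, $Y_s$ is locally cut out by finitely many equations in a space that is smooth of finite dimension over $\cQ$. The derivative is thus a perfect obstruction theory for $Y_s\to\cQ$. It gives a virtual pull-back $s^!$ of cycles \cite{Man}, which is the relative form of the localized Euler class \cite{Bru,Sie}. We need three properties.
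\begin{enumerate}[label=(V\arabic*)]
\item The map $s^!$ commutes with proper push-forward and smooth pull-back. Equations may be imposed in stages, and transverse equations may be solved.
\item Degrees are constant in families whose total zero space is proper over the base, provided that the cycle is specialized accordingly.
\item The degree depends only on $Y_s\to\cQ$, the obstruction complex and the cycle. It is multiplicative in products, and a regular zero over a smooth point of a reduced cycle contributes $+1$.
\end{enumerate}

Let $Z$ be a cell of dimension $0$, let $\rho\in Z(\bD)$ be $N$-good with $N$ large, and let $h$ be a boundary condition. Extend $h$ holomorphically to $Y^\circ(\Gamma)$, using a local retraction onto $\cL$ from the loops of local systems on $\Gamma$. Consider
\[
s=\bigl((\log m_f)_f,\ h-h(\rho)\bigr).
\]
Since $\rho$ is $N$-good, the zero set of $s$ is the set of decorations of $\rho$. It is compact by Lemma~\ref{lem-proper}. The determinant line bundles of the lattices make the zero space projective.

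The linearization of the face equations is commensurable with a complex of $\cW_+$-lattices whose fibre at $z\ne0$ computes $H^*(\Sigma,\Ad\rho(z))$. This cohomology lies in degree $1$, so $s$ is Fredholm.

We can compute its index with invariant forms, by the description of $\Omega$ in \S\ref{sub-X}. A vertex contributes $\dim b_x$. An edge contributes the dimension $-\delta(\lambda_e)$ of its stabilizer. Each gauge group and each face equation contributes $\dim H(O)=0$, and $h$ contributes $-\dim Z=0$. The dimension of $s^!b$ is therefore
\[
\sum_x\dim b_x-\sum_e\delta(\lambda_e)=0 .
\]

\begin{definition}
If $Z$ has type $u$, put $\ev_u(\Gamma)=\deg s^!b$.
\end{definition}

To compare different discs we use \emph{excision}. Let $\rho'$ be a disc whose poles lie in cells of dimension $0$. Suppose that $h$ is a local isomorphism on the manifold of discs with poles in the same cells. Choose small disjoint discs $\bD_j$ around the poles. Let $S'$ consist of the tuples of loops on the $\partial\bD_j$ that extend holomorphically to $\bD\setminus\bigcup_j\bD_j$ with outer boundary in $h^{-1}(h(\rho'))$.

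The Mayer--Vietoris sequence of the tangent bundle shows that $S'$ is a slice to the product of the cells on the $\bD_j$. By the last assertion of Lemma~\ref{lem-proper}, decorations over $\bD$ are the same as tuples of decorations over the $\bD_j$. The same sequence identifies the obstruction complexes, because the deformation complex is quasi-isomorphic to the tangent bundle away from the poles. By (V3), the contribution of $\rho'$ may be computed on the small discs, using $S'$.

\begin{lemma}\label{lem-indep}
The number $\ev_u(\Gamma)$ depends only on $u$ and $\Gamma$. For fixed $\Gamma$, it vanishes for all but finitely many $u$.
\end{lemma}

\begin{proof}
In a chart, slices through $\rho$ are graphs over a fixed complement to the tangent space of $Z(\bD)$. Any two are joined by a family of slices, so (V2) gives independence of the slice. Varying the value of $h$ shows in the same way that the count is locally constant on the $N$-good points. By Lemma~\ref{lem-good}, these form a connected subset of each component of $Z(\bD)$.

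A residual set of points of $Z(\bD)$ remains good on a given smaller disc, and excision shows that shrinking the disc does not change the count. Since the special fibre of the model is connected, any two germs lie in the same component once the disc is small enough. Thus the count depends only on the general points of $Z$, and hence only on $u$.

Finally, only finitely many cells meet the image of $Y(\Gamma)$, by Lemma~\ref{lem-proper} and N\'eron smoothening.
\end{proof}

\subsection{Skein relations and the product formula}

\begin{proposition}
Each $\ev_u$ is a linear functional on $\cS$.
\end{proposition}

\begin{proof}
Isotopy invariance and linearity in the $b_x$ are clear. We check the three moves, using (V1).

In (M1), the gluing element of the contracted edge joins two polygons into one polygon with a diagonal. This is a smooth pull-back, followed by the proper map that forgets the diagonal. The face equations are unchanged, and the new cycle is the composite by Theorem~\ref{thm-satake}(a).

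In (M2), let $L_{i-1},L_i,L_{i+1}$ be the lattices at the loop, with $L_i$ in the face $f$ that it bounds. The gluing element carries $(L_i,L_{i-1})$ to $(L_i,L_{i+1})$, and $m_f$ is this element, regarded as an automorphism of $L_i$. Solving for it leaves the equation $L_{i-1}=L_{i+1}$. The obstruction bundle of this equation is the quotient of the Lie algebra of the stabilizer of $L_i$ by that of the stabilizer of the side, which is $T\Gr^\lambda$. So we obtain the refined intersection in Theorem~\ref{thm-satake}(b). The other equations do not involve $L_i$, and we may push forward along the map that forgets it.

In (M3), the gluing element of the deleted edge ranges over a torsor under $H(\cW_+)$. It occurs exactly once in the equation of each adjacent face. One of these two equations determines it transversally, and the other becomes the equation of the merged face.
\end{proof}

\begin{theorem}\label{thm-product}
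Let $a,b\in\cS$, and let $\rho$ be a good disc of type $u$. For large $N$, the finite set $\mathcal D$ of Lemma~\ref{lem-two} satisfies
\[
\ev_u(ab)=\sum_{\rho'\in\mathcal D}\ev_{v(\rho')}(a)\,\ev_{w(\rho')}(b).
\]
\end{theorem}

\begin{proof}
We may assume that $a$ and $b$ are cellular networks $\Gamma_1$ and $\Gamma_2$ in general position. They meet, so their superposition $\Gamma$ is cellular.

Let the edges of $\Gamma_1$ be modifications at $0$, and those of $\Gamma_2$ modifications at $\epsilon$. At each crossing take the family of cycles in Theorem~\ref{thm-satake}(c). Impose the face equations and $h=\eta$. By Lemmas~\ref{lem-two} and~\ref{lem-proper}, the total zero space is proper over a ball of parameters $(\epsilon,\eta)$. The degree is therefore constant by (V2). At $(0,h(\rho))$ it equals $\ev_u(ab)$.

Now take $(\epsilon,\eta)$ as in Lemma~\ref{lem-two}. The zero space is a disjoint union of pieces indexed by $\rho'\in\mathcal D$. By excision, each piece can be computed on two small discs around $0$ and $\epsilon$, with a slice $S'$. Both restrictions of $\rho'$ are good. Hence we may deform $S'$ to a product of two slices without changing the zero set, and the problem becomes a product.

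On the disc around $0$, the edges of $\Gamma_2$ act as edges labelled $0$, and the crossings act as identity tensors. This network equals $\Gamma_1$ in $\cS$, so the first factor is $\ev_{v(\rho')}(a)$. In the same way, the second factor is $\ev_{w(\rho')}(b)$.
\end{proof}

\section{The basis of $\cS(\Sigma)$}\label{sec-basis}

By Lemma~\ref{lem-indep}, the functionals combine to a linear map
\[
\Phi\colon\cS\longrightarrow\bigoplus_{u\in\Trop}\C e_u,\qquad a\longmapsto\sum_u\ev_u(a)\,e_u .
\]
In this section we prove that $\Phi$ is bijective.

\subsection{Elements attached to components}
By Lemma~\ref{lem-P}, the set $P_g(0)=\{t\in H(K)^{2g}\mid\Pi(t)\in H(O)\}$ has dimension at most $0$. Let $D$ be an irreducible component of dimension $0$. It is stable under conjugation by $H(O)$. Let $\lambda_e$ be the side lengths of its general polygon, and put $|D|=\sum_e\delta(\lambda_e)$.

Define $\ev_u(D)$ as the virtual count on $[D/H(O)]$ for the equations $\Pi(t)=1$ in $H$ and $h=h(\rho)$. This count is supported on the lattices $L$ such that $\rho$, written in a basis of $L$, lies in $D$.

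\begin{lemma}\label{lem-D}
There is an element $a_D\in\cS$ with $\ev_u(a_D)=\ev_u(D)$ for all $u$. As a function of the matrix entries, $a_D$ has degree at most $C(1+|D|)$.
\end{lemma}

\begin{proof}
Write each $\lambda_e$ as a sum of labels, and subdivide the sides of the general polygon of $D$ by the corresponding unique chains. By the proof of Lemma~\ref{lem-P}, the closure of the set of these polygons is an irreducible top cycle $b$. Let $\Gamma_b$ be the network dual to the standard $4g$-gon with these subdivided sides, with $b$ at its only vertex. Its faces are one large face and the bigons between parallel edges.

Impose first the equations of the bigons, working modulo a deep congruence subgroup. Forgetting the lattices in the bigons maps their zero space properly to $[P_g(0)/H(O)]$. The push-forward of the virtual class is a cycle of dimension $0$.

Over the locus where all side lengths equal $\lambda_e$, the chains are unique and form open orbits. There the equations are transverse, and the map is an isomorphism onto an open part of $D$. Elsewhere some side is shorter. So the push-forward is $[D]+\sum m_{D'}[D']$ with $|D'|<|D|$.

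The remaining equations are pulled back from $[P_g(0)/H(O)]$. By (V1),
\[
\ev_u(\Gamma_b)=\ev_u(D)+\sum m_{D'}\ev_u(D'),
\]
with integers $m_{D'}$ independent of $u$. The network $\Gamma_b$ has $O(1+|D|)$ edges, so induction on $|D|$ finishes the proof.
\end{proof}

\subsection{Unitriangularity}
We use Mazur's inequality and the Hodge--Newton decomposition \cite{Katz} in the following form. Let $A\in\SL(K)$ be diagonal, with eigenvalues whose leading terms are pairwise distinct and whose valuations form the dominant coweight $\nu$. Then
\begin{equation}\label{eq-mazur}
\dist(L,AL)\ge\nu,\quad\text{with equality if and only if }L=z^xL_0\text{ for a coweight }x .
\end{equation}

Let $\mathbf u$ be a dominant lift of $u\in\Trop$, put $\nu=\nu(u)$, and let $x$ be any coweight. Let $E(\mathbf u,x)\subset H(K)^{2g}$ be the family of $H(O)$-conjugates of $z^{-x}\rho(y)z^x$, for general $y\in z^{\mathbf u}\bT(O)$. Let $P_i=P_i(\mathbf u,x)$ be the closure of its projection to $H(K)^{2g_i}$. Put $M=\SL(O)z^\nu\SL(O)$.

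\begin{lemma}\label{lem-max}
We have $\dim P_1=\dim P_2=\delta(\nu)/2$. At a general point of $E=E(\mathbf u,x)$:
\begin{enumerate}[label={\rm(\alph*)}]
\item the maps $P_i\to M$ given by $\Pi$ and $\zeta\Pi^{-1}$ are submersions;
\item $TE=TP_1\times_{TM}TP_2$;
\item $TE/\fh(O)$ maps isomorphically to the tangent space of a cell of type $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\Pi(\rho_1)$, which we may take to be diagonal. The tangent space of $M$ at $A$ is $\fh(O)+\Ad_A\fh(O)$. Conjugation gives the subspace $(1-\Ad_A)\fh(O)$. The eigenvalues have distinct leading terms, so this subspace contains all the root components. Varying $y$ gives all of $\operatorname{Lie}T(O)$. This proves (a).

The space $TE$ contains $\fh(O)$ and surjects onto the tangent space of the cell. Hence $\dim TE\ge0$, by \S\ref{sub-X}. On the other hand, $TE\subset TP_1\times_{TM}TP_2$. By (a) and Lemma~\ref{lem-P},
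\[
0\le\dim TE\le\dim P_1+\dim P_2-\delta(\nu)\le0 .
\]
Equality holds throughout, and the remaining assertions follow.
\end{proof}

\begin{proposition}\label{prop-tri}
For each $u\in\Trop$ with dominant lift $\mathbf u$, there is an element $a_u\in\cS$ of degree at most $C(1+|\mathbf u|)$ such that
\[
\Phi(a_u)=e_u+\sum_{\nu(u')<\nu(u)}m_{u'}e_{u'} .
\]
\end{proposition}

\begin{proof}
Take $x=x(\mathbf u)$ from Lemma~\ref{lem-fixed}, and put $P_i=P_i(\mathbf u,x)$. Let $D$ be the closure of
\[
\{(t_1,t_2)\in P_1\times P_2\mid\Pi(t_1)^{-1}L_0=\Pi(t_2)L_0\in\Gr^{\nu^*}\}.
\]
Both maps to $\Gr^{\nu^*}$ are $H(O)$-equivariant, and the stabilizers are connected. So $D$ is irreducible. It has dimension $0$ by Lemma~\ref{lem-max}, and is therefore a component of $P_g(0)$.

Put $a_u=a_D$. The entries of $\rho(y)$ are fixed rational functions, and $|x|=O(1+|\mathbf u|)$. Hence $|D|=O(1+|\mathbf u|)$, and Lemma~\ref{lem-D} gives the degree bound.

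\emph{The support.} Let $\rho'$ be general of type $u'$. Suppose that, in a basis of some lattice $L'$, it is a point $(t_1',t_2')$ of $D$. Then $\dist(L',\Pi(\rho_1')L')\le\nu$, so $\nu(u')\le\nu$ by \eqref{eq-mazur}.

Assume now that $\nu(u')=\nu$. By \eqref{eq-mazur}, the point $(t_1',t_2')$ belongs to one of the countably many families $E(\mathbf u',x')$, and it is general there. Hence $P_i(\mathbf u',x')\subset P_i$. Both sets are irreducible of dimension $\delta(\nu)/2$ by Lemma~\ref{lem-max}, so they are equal. Thus $t_i'$ is a general point of $P_i$.

After conjugating by $H(O)$, we can therefore write
\[
t_1'=k\,z^{-x}\rho_1(y_1)z^x\,k^{-1},\qquad t_2'=z^{-x}\tau\rho_2(y_2)\tau^{-1}z^x,
\]
with $k\in H(O)$, general $y_i\in z^{\mathbf u_i}\bT_i(O)$, and $\tau\in z^{\mathbf u_\tau}T_H(O)$. Both $\Pi(t_1')=\zeta\Pi(t_2')^{-1}$ and $\Pi(\rho_1(y_1))$ are regular diagonal matrices of valuation $\nu$. So $k$ normalizes $T_H$, and its image $w$ in $S_n$ lies in $W_\nu$.

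Replace $y_1$ by $wy_1$. By Lemmas~\ref{lem-weyl} and~\ref{lem-fixed}, this keeps $y_1$ in $z^{\mathbf u_1}\bT_1(O)$ and moves $k$ into $T_H(O)$. We can then absorb $k$ into $\tau$. Thus $\rho'=\rho(y)$ with $y\in z^{\mathbf u}\bT(O)$, and $L'=z^xL_0$. By Proposition~\ref{prop-FN}, $u'=u$.

\emph{The leading coefficient.} Two such presentations of $\rho'$ differ by an element of $W_\nu$. By Lemma~\ref{lem-fixed}, they give the same lattice $L'$. So the zero set defining $\ev_u(D)$ is one point.

By Lemma~\ref{lem-max}(a), the set $D$ is smooth at this point and $\Pi\colon D\to H(O)$ is a submersion. By parts (b) and (c), its fibre modulo $H(O)$ is locally isomorphic to the cell, which is transverse to the slice. The zero is thus regular, and $\ev_u(D)=1$ by (V3).
\end{proof}

\subsection{Proofs of the main results}\label{sub-proof}

\begin{theorem}\label{thm-iso}
The map $\Phi$ is bijective.
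\end{theorem}

\begin{proof}
Only finitely many dominant coweights lie below a given one. Proposition~\ref{prop-tri} and induction on $\nu(u)$ therefore show that $\Phi$ is surjective, and that the elements $\Phi(a_u)$ are linearly independent.

By Theorem~\ref{thm-product}, the kernel $I$ of $\Phi$ is an ideal. Let $\cS_{\le N}$ be the image in $\cS$ of the invariant polynomials of degree at most $N$ in $2g$ matrices. The number of cocharacters $\mathbf u$ with $|\mathbf u|\le N$ and dominant image in $T$ grows like $N^d$. At most $n!$ of them give the same tropical point. By the degree bound in Proposition~\ref{prop-tri}, there is $c>0$ such that, for large $N$,
\[
\dim\Phi(\cS_{\le N})\ge cN^d .
\]

The invariant polynomials form a finitely generated graded ring, so this inequality shows that $\cS/I$ has Krull dimension at least $d$. By Theorem~\ref{thm-domain}, $\cS$ is a domain of dimension $d$. Hence $I=0$.
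\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB} and Corollary~\ref{corC}]
Put $\vartheta_u=\Phi^{-1}(e_u)$. By Theorem~\ref{thm-iso}, these elements form a basis of $\cS$, and $\ev_u$ is the coefficient of $\vartheta_u$.

The unit of $\cS$ is a cellular network with all labels $0$. A disc has a decoration for this network only if it has no pole. In that case the decoration is unique and is a regular zero. Hence $\Phi(1)=e_0$, that is, $\vartheta_0=1$.

The definition of $\ev_u(\Gamma)$ does not involve $\gamma$. It depends only on the embedded network and on the general local system of type $u$. So $\ev_{f(u)}(f(a))=\ev_u(a)$ for every mapping class $f$, which completes the proof of Theorem~\ref{thmA}(a).

Finally, apply Theorem~\ref{thm-product} to $a=\vartheta_v$ and $b=\vartheta_w$. This gives
\[
c_{vw}^u=\ev_u(\vartheta_v\vartheta_w)=\#\{\rho'\in\mathcal D\mid v(\rho')=v,\ w(\rho')=w\},
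\]
which proves Theorem~\ref{thmB} and Theorem~\ref{thmA}(b). Corollary~\ref{corC} follows from Theorem~\ref{thm-domain}.
\end{proof}

\end{document}
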